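\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pf}{g|\varphi|^4}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\mnorm}[1]{[\![#1]\!]}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\eps}{\varepsilon}

\title{Gaussian asymptotics for the $|\varphi|^4$ model\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

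\begin{abstract}
  We consider the nearest-neighbour $\pf$ model on $\ZZ^d$ with one or two
  components. For every $d\ge5$ and every $g>0$ we show that its critical
  Green's function is asymptotic to a positive multiple of $|x|^{2-d}$. The
  same is true of the nearest-neighbour Ising and XY models in every dimension
  $d\ge 5$. It follows that the critical spin fields converge to the Gaussian
  free field.

  No expansion and no small parameter is used. Existence of the amplitude
  comes from a Harnack inequality in Fourier space, which we derive from
  reflection positivity. Positivity of the amplitude comes from cutting the
  walks of the random walk representation at their lowest point.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Above four dimensions, the critical two-point function of a ferromagnetic spin
system on $\ZZ^d$ is predicted to behave at long distances like the Green's
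function of simple random walk, however strong the interaction. Proofs of such
asymptotic formulas have relied on the lace expansion or the renormalisation
group, and both need a small parameter. Methods based on correlation
inequalities and reflection positivity \cite{FSS,Aiz82,Fro82,DP} need no small
parameter, but they have produced bounds and not asymptotics. In this paper we
obtain the asymptotic formula without a small parameter for nearest-neighbour
models with spins in $\RR$ or $\RR^2$. The models and their critical points
are defined in Section~\ref{sec:green}.

\begin{theorem}
  \label{thm:intro}
  Let $d\ge5$ and $n\in\{1,2\}$. Let $\pair{\cdot}$ be the expectation of the
  critical nearest-neighbour $n$-component $\pf$ model with any $g>0$, or of
  the critical nearest-neighbour Ising model $(n=1)$ or XY model $(n=2)$.
  There is a constant $C>0$ such that
  \begin{equation}
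    \label{eq:intro}
    \pair{\varphi_a\cdot\varphi_b}\sim\frac{C}{|b-a|^{d-2}},
    \qquad\text{as } |b-a|\to\infty.
  \end{equation}
\end{theorem}

Brydges, Helmuth and Holmes \cite{BHH} proved \eqref{eq:intro} for $n=1,2$ and
sufficiently small $g$, extending Sakai's result for $n=1$ \cite{Sakai15}.
Park \cite{Park} has since treated all $n$, again for small $g$. At arbitrary
coupling the strongest earlier result is that of Duminil-Copin and Panis
\cite{DP}, who showed for $n=1$ that the two-point function lies between two
multiples of $|b-a|^{2-d}$. For $n=2$ at strong coupling we know of no lower
bound better than the order $|b-a|^{1-d}$ that follows from Simon's inequality
\cite{Simon}. Thus the existence of the limit in \eqref{eq:intro} is new for
$n=1$, and for $n=2$ the exponent is new as well.

The proof has two independent parts. The first shows that the limit defining
$C$ exists. It rests on the observation that the reciprocal of the Fourier
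transform of the two-point function is concave, in a suitable variable, along
all axial and diagonal lines. The second shows that $C\neq0$. The lower bound
of \cite{DP} uses the switching lemma for random currents, which is special to
$n=1$. We work instead with the random walk representation of Brydges,
Fr\"ohlich and Spencer \cite{BFS}, and show that its walks are diffusive.

\section{Walks and local times}
\label{sec:walks}

This section introduces the weighted walks on which the lower bound is based.
Throughout the paper $d\ge5$.

\subsection{Notation}

Let $e_1,\dots,e_d$ be the standard basis of $\ZZ^d$, and write $x\sim y$ for
nearest neighbours. The \emph{height} of a site $x$ is its first coordinate
$x_1$. We write $|x|$ for the Euclidean norm, $\mnorm{x}=\max\{|x|,1\}$ and
$U(x)=\mnorm{x}^{2-d}$. The following elementary bounds hold for $r\ge1$:
\begin{equation}
  \label{eq:U}
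  \begin{gathered}
  \sum_{|x|\le r}U(x)\le Cr^2,\qquad
  \sum_{|x|>r}U(x)^2\le \frac Cr,\qquad
  \sum_{|x|\le r}\mnorm{x}^{6-2d}\le Cr,\\
  U*U(x)\le C\mnorm{x}^{4-d}.
  \end{gathered}
\end{equation}
We also use that $U(x)\le\mnorm{x}^{-3}$, and that $U(y)\le CU(x)$ when
$x\sim y$.

A \emph{walk} $\omega=(\omega_1,\dots,\omega_k)$ is a non-empty finite sequence
of sites with $\omega_i\sim\omega_{i+1}$. We write $|\omega|=k$ for its number
of \emph{sites}. The notation $\omega\colon a\to b$ means that $\omega_1=a$ and
$\omega_k=b$, and $\omega\colon a\to\cdot$ leaves the endpoint free.

A \emph{local time} is a finitely supported function
$N\colon\ZZ^d\to\{0,1,2,\dots\}$, and $|N|=\sum_xN(x)$. The local time
$N_\omega(x)$ of a walk counts its visits to $x$. The empty sequence has local
time $0$, and $\delta_x$ is the local time of the walk $(x)$. When a walk
appears as the argument of a function of local times it stands for its local
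time, so that $\omega+\eta$ means $N_\omega+N_\eta$. Intersections are counted
by $I(N,M)=\sum_xN(x)M(x)$.

\subsection{Weights}

A \emph{weight} is a strictly positive function $z$ on local times with
$z(0)=1$. Let $z(N\mid M)=z(N+M)/z(M)$. We \emph{cut} a walk $\omega$ into two
pieces $\omega',\omega''$ by deleting one of its steps. Then
\begin{equation}
  \label{eq:cut}
  z(\omega\mid M)=z(\omega'\mid M)\,z(\omega''\mid M+\omega')
  =z(\omega''\mid M)\,z(\omega'\mid M+\omega'').
\end{equation}
Reversing a walk does not change its weight.

\begin{assumptions}
  \label{as:W}
  The sum $X=\sum_{\omega\colon0\to\cdot}z(\omega)$ is finite, and there is a
  constant $K$ such that the following hold for all local times $N,M,M'$ and
  all $a,b\in\ZZ^d$.
  \begin{enumerate}[label=\textup{(W\arabic*)}]
  \item\label{W1} $z$ is invariant under the automorphisms of $\ZZ^d$.
  \item\label{W2} $z(N\mid M+M')\ge3^{-I(N,M')}\,z(N\mid M)$.
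  \item\label{W3} $\displaystyle\sum_{\omega\colon a\to b}z(\omega\mid M)\le KU(b-a)$
    \ and\ \ $\displaystyle\sum_{\omega\colon a\to\cdot}z(\omega\mid M)\le X$.
  \item\label{W4} For each $T\ge1$ there is a function $V_T$, independent of
    $M$, with $\sum_xV_T(x)\le KT$ and
    $V_T(x)\le K\min\{U(x),T\mnorm{x}^{-d}\}$, such that
    \[
      \sum_{\omega\colon a\to b,\ |\omega|\le T}z(\omega\mid M)\le V_T(b-a).
    \]
  \end{enumerate}
\end{assumptions}

The bounds \ref{W3} and \ref{W4} are uniform in $M$. By \eqref{eq:cut} we may
therefore sum over one piece of a walk with the others held fixed. A piece that
is summed in this way loses any constraint on its height. Only the piece that
is summed last can keep such a constraint.

\section{The Green's function}
\label{sec:green}

\subsection{The spin models}

Let $n\in\{1,2\}$. The \emph{single-spin measure} $\lambda$ on $\RR^n$ is
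either
\begin{equation}
  \label{eq:lambda}
  \lambda(d\varphi)=\exp\bigl\{-g(\tfrac12|\varphi|^2)^2-\mu\,\tfrac12|\varphi|^2\bigr\}\,d\varphi,
  \qquad g>0,\ \mu\in\RR,
\end{equation}
or the uniform measure on the unit sphere. The second choice gives the Ising
and XY models. For $\beta>0$ and finite $\Lambda\subset\ZZ^d$, let
$\pair{\cdot}^\Lambda_\beta$ be the expectation of the probability measure
proportional to
\begin{equation}
  \label{eq:gibbs}
  \exp\Bigl\{\beta\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\varphi_x\cdot\varphi_y\Bigr\}
  \prod_{x\in\Lambda}\lambda(d\varphi_x).
\end{equation}

\begin{definition}
  The \emph{Green's function}, \emph{susceptibility} and \emph{critical point}
  are
  \begin{gather*}
    G_\beta(b-a)=\lim_{\Lambda\uparrow\ZZ^d}\tfrac1n\pair{\varphi_a\cdot\varphi_b}^\Lambda_\beta,
    \qquad \chi(\beta)=\sum_xG_\beta(x),\\
    \beta_c=\sup\{\beta:\chi(\beta)<\infty\}.
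  \end{gather*}
\end{definition}

The limit is increasing by Ginibre's inequality, which is recalled in
Section~\ref{sec:classical}. Hence it does not depend on the exhaustion, and it
has all the symmetries of $\ZZ^d$.

The $\pf$ model is often parametrised differently. As in \cite{BHH}, with the
lattice Laplacian as kinetic term, let $G_{g,\nu}$ be the Green's function for
\eqref{eq:lambda} with $\mu=\nu+2d$ and $\beta=1$, and let
$\nu_c=\nu_c(g)=\inf\{\nu:\sum_xG_{g,\nu}(x)<\infty\}$.

\subsection{Main result}

Theorem~\ref{thm:intro} is made precise as follows.

\begin{theorem}
  \label{thm:main}
  Let $d\ge5$ and $n\in\{1,2\}$. Let $G$ be either $G_{\beta_c}$, for any of
  the single-spin measures above, or $G_{g,\nu_c}$, for any $g>0$. There is a
  constant $A\in(0,\infty)$ such that
  \begin{equation}
    G(x)\sim\frac{A}{|x|^{d-2}},\qquad\text{as }|x|\to\infty.
  \end{equation}
\end{theorem}

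Scaling limits of these models are known to be Gaussian \cite{Aiz82,Fro82}.
Theorem~\ref{thm:main} identifies the covariance and removes the need for
subsequences.

\begin{corollary}[Proof in Section~\ref{sec:gff}]
  \label{cor:gff}
  In the setting of Theorem~\ref{thm:main}, let the law of $\varphi$ be a weak
  limit, as $\Lambda\uparrow\ZZ^d$, of the critical measures \eqref{eq:gibbs}.
  For continuous and compactly supported $f\colon\RR^d\to\RR^n$, the random
  variable $L^{-(d+2)/2}\sum_xf(x/L)\cdot\varphi_x$ converges in distribution
  as $L\to\infty$ to a centred Gaussian with variance
  $A\iint f(x)\cdot f(y)\,|x-y|^{2-d}\,dx\,dy$.
\end{corollary}

Theorem~\ref{thm:main} is expected to hold for all $n\ge1$. We do not prove
this: our argument needs Ginibre's inequality, which is not available for
$n\ge3$. Since we use reflection positivity, we also do not treat general
finite-range interactions or the Edwards model, both of which are covered at
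weak coupling by \cite{BHH}. Finally, our proof gives no rate of convergence.

\subsection{Related results}

For the Ising model, Sakai's lace expansion \cite{Sakai07,Sakai22} gives
\eqref{eq:intro} when the dimension is large or the interaction is spread out.
For $d=4$ and small $g$ see \cite{ST}. Another perturbative approach to
two-point function bounds in high dimensions is developed in \cite{DMPS}, and
the non-perturbative bounds of \cite{DP} are extended to the Ising model in a
magnetic field in \cite{Panis}.

Spectral representations of the two-point function in the axial and diagonal
directions are well known. Aizenman and Duminil-Copin \cite{AD} used them to
prove a sliding-scale infrared bound. Qiu \cite{Qiu} recently combined the two
families of mirrors, through an analytic continuation in the angle, to show
that subsequential scaling limits of reflection positive two-point functions on
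$\ZZ^3$ are rotationally invariant. Section~\ref{sec:RP} uses the same two
families of mirrors. Its argument is a real-variable one, and it also
determines the radial dependence.

Inequalities of the type \ref{W2} and \ref{W3} go back to \cite{BFS,Fro82}; see
\cite{FFS} for an account. Cutting a self-avoiding walk at an extremal point is
an idea of Hammersley and Welsh \cite{HW}. The bound on the susceptibility in
Lemma~\ref{lem:chi} is the mean-field bound of \cite{Aiz82,Fro82,AG}. We
include a proof that covers all our models at once.

\section{Classical inequalities and overview}
\label{sec:overview}

In this section we reduce Theorem~\ref{thm:main} to three propositions.

\subsection{Classical inequalities}
\label{sec:classical}

We use the following known results. Let
$\pair{F;F'}=\pair{FF'}-\pair{F}\pair{F'}$, and let
$\hat G(p)=\sum_xG(x)e^{ip\cdot x}$ and $\eps(p)=2\sum_j(1-\cos p_j)$.

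\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} \emph{Ginibre's inequality} \cite{Ginibre}. Generalise
  \eqref{eq:gibbs} by giving each edge its own coupling $J_{xy}\ge0$ and each
  site its own $O(n)$-invariant measure with faster than Gaussian decay, and
  let $Z$ be the partition function. Suppose each of $F,F'$ is either of the
  form $\varphi_x\cdot\varphi_y$ or a bounded non-decreasing function of a
  single $|\varphi_x|$. Then $Z^2\pair{F;F'}$ is a power series in the
  couplings with non-negative coefficients. In particular
  $\pair{F;F'}\ge0$. The statement about coefficients is what the proof by
  duplicate variables establishes.

\item\label{C2} \emph{The Messager--Miracle-Sol\'e inequalities}
  \cite{MMS,Schrader,Hegerfeldt}. We have $G_\beta(x+e_i)\le G_\beta(x)$ if
  $x_i\ge0$, and $G_\beta(x+e_i-e_j)\le G_\beta(x)$ if $x_i\ge x_j$.
  Consequently $G_\beta(x)\le G_\beta(y)$ when $|x|_\infty\ge|y|_1$, and
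  $G_\beta(x)\le C_d\,\chi(\beta)\mnorm{x}^{-d}$.

\item\label{C3} \emph{The infrared bound} \cite{FSS},
  \cite[Appendix~A]{Sokal}. If $\chi(\beta)<\infty$ then
  $0\le\beta\hat G_\beta(p)\le1/\eps(p)$ and $\beta G_\beta(x)\le C_dU(x)$.

\item\label{C4} \emph{Divergence of the susceptibility}
  \cite{FSS,Simon,Lieb,Rivasseau,BFS}. We have $0<\beta_c<\infty$ and
  $\nu_c\in\RR$. The susceptibility is infinite at $\beta_c$ and at $\nu_c$.
\end{enumerate}

By \ref{C1} the finite volume two-point function is increasing in $\beta$ and
$\Lambda$, and decreasing in $\nu$. Exchanging monotone limits gives
\begin{equation}
  \label{eq:leftcont}
  G_\beta\uparrow G_{\beta_c}\ \text{ as }\beta\uparrow\beta_c,
  \qquad
  G_{g,\nu}\uparrow G_{g,\nu_c}\ \text{ as }\nu\downarrow\nu_c.
\end{equation}
In particular $\chi(\beta)\uparrow\infty$ as $\beta\uparrow\beta_c$, and both
critical Green's functions are bounded by a multiple of $U$.

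\subsection{The three steps}

\paragraph{Step one}
expresses the subcritical Green's function as a sum over walks. The important
point is that the constant $K$ is uniform up to the critical point.

\begin{proposition}[Proof in Section~\ref{sec:verification}]
  \label{prop:rep}
  For each single-spin measure $\lambda$ there is a constant $K$ with the
  following property. For every $\beta\in(0,\beta_c)$ there is a weight $z$
  that satisfies Assumptions~\ref{as:W} with this $K$, and such that
  $\sum_{\omega\colon a\to b}z(\omega)=\beta G_\beta(b-a)$.
\end{proposition}

\paragraph{Step two}
shows that such walks are diffusive: their mean displacement is at most of
order $\sqrt X$.

\begin{proposition}[Proof in Section~\ref{sec:cut}]
  \label{prop:diffusive}
  Under Assumptions~\ref{as:W} there is a constant $C=C(d,K)$ such that
  \begin{equation}
    \sum_x|x|\sum_{\omega\colon0\to x}z(\omega)\le CX^{3/2}.
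  \end{equation}
\end{proposition}

\paragraph{Step three}
shows that the amplitude exists, though it may a priori be zero.

\begin{proposition}[Proof in Section~\ref{sec:RP}]
  \label{prop:limit}
  For $G$ as in Theorem~\ref{thm:main}, the limit
  $A=\lim_{|x|\to\infty}|x|^{d-2}G(x)$ exists in $[0,\infty)$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:limit} we need only show that $A>0$. First let
$G=G_{\beta_c}$. For $\beta\in[\beta_c/2,\beta_c)$,
Propositions~\ref{prop:rep} and \ref{prop:diffusive} give
$\sum_x|x|G_\beta(x)\le C_1\chi(\beta)^{3/2}$, with $C_1$ independent of
$\beta$. Let $L=2C_1\chi(\beta)^{1/2}$. By Markov's inequality,
\[
  \sum_{|x|\le L}G_{\beta_c}(x)\ge\sum_{|x|\le L}G_\beta(x)
  \ge\tfrac12\chi(\beta)=\frac{L^2}{8C_1^2}.
\]
As $\beta\uparrow\beta_c$ we have $L\to\infty$. If $A$ were zero, the left-hand
side would be $o(L^2)$. Hence $A>0$.

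Now let $G=G_{g,\nu_c}$, and let $\lambda$ be given by \eqref{eq:lambda} with
$\mu=\nu_c+2d$. For this $\lambda$ we have $G=G_1$, and $\chi(1)=\infty$ by
\ref{C4}. Therefore $\beta_c\le1$ and $G\ge G_{\beta_c}$, so $A>0$ by the first
case. \qed

\subsection{Outline of the remainder of the paper}

Section~\ref{sec:cut} proves Proposition~\ref{prop:diffusive}, using only
Assumptions~\ref{as:W}. Section~\ref{sec:RP} proves
Proposition~\ref{prop:limit} and makes no use of walks.
Section~\ref{sec:verification} verifies Assumptions~\ref{as:W} for the spin
models. These three sections can be read independently.

\section{Cutting a walk at its lowest point}
\label{sec:cut}

In this section $z$ satisfies Assumptions~\ref{as:W}, and constants depend only
on $d$ and $K$. For an integer $\ell\ge0$, let $h(\ell)$ be the total weight of
the walks that start at $0$ and stay at height at least $-\ell$. Then $h$ is
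non-decreasing and $0<h(\ell)\le X$.

\subsection{Half-space walks}

\begin{lemma}
  \label{lem:moment}
  $\sum_x|x|\sum_{\omega\colon0\to x}z(\omega)\le2d\,h(0)X$.
\end{lemma}

\begin{proof}
  By \ref{W1} it suffices to prove the bound $h(0)X$ with $|x|$ replaced by
  $\max\{x_1,0\}$. For each $k$ with $0\le k<x_1$, cut $\omega$ at its first
  step from height $k$ to height $k+1$. The two pieces determine $\omega$ and
  $k$. By \ref{W3} the sum over the second piece is at most $X$. The first
  piece is a walk from $0$ whose endpoint is one of its highest sites. After
  reversal, translation and reflection, these are the walks counted by $h(0)$.
\end{proof}

It remains to prove that $h(0)^2\le CX$. Cutting a walk at its lowest point
produces two half-space walks, so this would be clear if the two pieces did not
interact. They do interact, and when $d\le6$ the bounds in
Assumptions~\ref{as:W} are too weak to control their intersections directly. We
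will instead switch the interaction on gradually, moving outwards from the
lowest point.

We call an integer $r\ge1$ \emph{extremal} if, with $\theta=h(r)/r$,
\begin{equation}
  \label{eq:extremal}
  h(\ell)\le\theta\max\{\ell,r\}\qquad\text{for all }\ell\ge0.
\end{equation}
Starting the interpolation at an extremal scale will spare us any a priori
estimate on the growth of $h$.

\subsection{The interpolation}

Let $\omega=(\omega_1,\dots,\omega_k)$, and let $\tau$ be the first index at
which the height of $\omega$ is minimal. For integers $i,j\ge1$ let
\[
  \alpha=(\omega_1,\dots,\omega_{\tau-i}),\qquad
  \alpha'=(\omega_{\tau+j},\dots,\omega_k),
\]
and let $\gamma$ be the part of $\omega$ between them. The outer pieces
$\alpha,\alpha'$ may be empty. If neither is, then $|\gamma|=i+j-1$. Define
\begin{equation}
  \label{eq:W}
  W_{i,j}(\omega)=z(\alpha)\,z(\alpha')\,z(\gamma\mid\alpha+\alpha')
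  =z(\omega)\,\frac{z(\alpha)z(\alpha')}{z(\alpha+\alpha')}.
\end{equation}
This is the weight of $\omega$ with the interaction between $\alpha$ and
$\alpha'$ removed. It equals $z(\omega)$ if an outer piece is empty. Let $B$ be
the event that $\alpha'$ visits the last site of $\alpha$, and $B'$ the event
that $\alpha$ visits the first site of $\alpha'$. Both events require that
neither outer piece is empty. For $s\ge1$ let
\begin{equation}
  Y_s=\frac1s\sum_{\omega\colon0\to\cdot}\ \sum_{i+j=s+1}W_{i,j}(\omega),
  \qquad
  E_s=\frac1s\sum_{\omega\colon0\to\cdot}\ \sum_{i+j=s+1}W_{i,j}(\omega)
  (\mathbf 1_B+\mathbf 1_{B'}).
\end{equation}

\begin{lemma}
  \label{lem:interp}
  $Y_s\le X+\sum_{s'\ge s}E_{s'}$ for all $s\ge1$.
\end{lemma}

\begin{proof}
  Fix $\omega$. If $\alpha$ is empty then $W_{i+1,j}=W_{i,j}$. Otherwise write
  $N_\alpha=M+\delta_w$, where $w$ is the last site of $\alpha$. By
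  \eqref{eq:W} and \ref{W2},
  \[
    \frac{W_{i+1,j}}{W_{i,j}}=\frac{z(\delta_w\mid M+\alpha')}{z(\delta_w\mid M)}
    \ge3^{-N_{\alpha'}(w)}\ge1-\mathbf 1_B.
  \]
  In the same way $W_{i,j+1}\ge(1-\mathbf 1_{B'})W_{i,j}$. Comparing
  coefficients shows that
  \[
    \frac1{s+1}\sum_{i+j=s+2}W_{i,j}
    =\frac1s\sum_{i+j=s+1}\Bigl(\frac i{s+1}W_{i+1,j}+\frac j{s+1}W_{i,j+1}\Bigr).
  \]
  Hence the contributions of $\omega$ to $Y_s$ and $E_s$ satisfy
  $Y_s(\omega)\le Y_{s+1}(\omega)+E_s(\omega)$. For $s\ge|\omega|$ one outer
  piece is always empty, so $Y_s(\omega)=z(\omega)$. Iterate, and then sum over
  $\omega$.
\end{proof}

\subsection{Bounds on the error terms}

\begin{lemma}
  \label{lem:error}
  If $r$ is extremal and $S\ge2r^2$ is an integer, then
  \[
    \sum_{S\le s<2S}E_s\le C\theta^2S^{-1/4}.
  \]
\end{lemma}

\begin{proof}
  The triple $(\alpha,\gamma,\alpha')$ determines $(\omega,i,j)$. The only
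  property of $\tau$ that we use is that no site of $\alpha$ or $\alpha'$ is
  lower than the lowest site of $\gamma$. This property is preserved by
  reversal, so it is enough to treat the terms containing $\mathbf 1_B$.

  Translate $\omega$ so that $\alpha$ ends at $0$. Then $\gamma$ starts at a
  neighbour of $0$ and ends at some site $y$, and $S\le|\gamma|<2S$. Let
  $-D\le0$ be the minimal height of $\gamma$. The walk $\alpha'$ starts at a
  neighbour of $y$ and visits $0$. Cut it just before its first visit to $0$,
  into a possibly empty piece $\eta$ and a walk $\alpha''\colon0\to\cdot$.

  Consider the terms in which $D$ lies in a given set of integers with maximum
  $\ell$. Suppose that $F(y)$ bounds the sum of $z(\gamma\mid M)$ over the
  corresponding walks $\gamma$ ending at $y$, for every $M$. Relax the
  constraint on $\alpha$ and $\alpha''$ to the condition that they stay at
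  height at least $-\ell$, and write
  $z(\alpha')=z(\alpha'')z(\eta\mid\alpha'')$. Summing over $\gamma$ gives at
  most $F(y)$. Summing next over $\eta$ gives at most $CU(y)$ by \ref{W3}.
  Finally, $\alpha$ and $\alpha''$ each contribute $h(\ell)$. These terms
  therefore contribute at most
  \begin{equation}
    \label{eq:errgeneral}
    \frac CS\,h(\ell)^2\sum_yF(y)U(y).
  \end{equation}
  Let $V=V_{2S}$ and $\ell_0=\lceil S^{5/8}\rceil$, so that
  $\ell_0\ge\max\{r,2\}$.

  \emph{The terms with $D\le\ell_0$.} The walk $\gamma$ can be cut at any of at
  least $S/2$ steps, so by \ref{W4} we may take
  \[
    F(y)=\frac2S\sum_{x\sim0}\ \sum_{u}\sum_{u'\sim u}V(u-x)V(y-u').
  \]
  Then $F(y)\le CS^{-1}\mnorm{y}^{4-d}$ and $\sum_yF(y)\le CS$. We use the
  first bound for $|y|\le\sqrt S$ and the second for $|y|>\sqrt S$. With
  \eqref{eq:U} this gives $\sum_yF(y)U(y)\le CS^{-1/2}$. By
  \eqref{eq:extremal}, the quantity \eqref{eq:errgeneral} is at most
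  $C\theta^2\ell_0^2S^{-3/2}\le C\theta^2S^{-1/4}$.

  \emph{The terms with $\ell<D\le2\ell$, where $\ell=2^m\ell_0$ and $m\ge0$.}
  Cut $\gamma$ just after its first visit to height $-\ell$. We may take
  \[
    F(y)=\sum_{x\sim0}\ \sum_{u:\,u_1=-\ell}\ \sum_{u'\sim u}V(u-x)V(y-u').
  \]
  We claim that $\sum_yV(y-u')U(y)\le CS|u'|^{2-d}\le CS\ell^{-3}$. For
  $|y|\ge|u'|/2$ this follows from $\sum V\le CS$. For $|y|<|u'|/2$ it follows
  from $V(y-u')\le CS|u'|^{-d}$ and \eqref{eq:U}. The bound
  $V(x)\le CS\mnorm{x}^{-d}$ also gives
  $\sum_{u:\,u_1=-\ell}V(u-x)\le CS/\ell$. Hence
  $\sum_yF(y)U(y)\le CS^2\ell^{-4}$, and these terms contribute at most
  $CS^{-1}h(2\ell)^2S^2\ell^{-4}\le C\theta^2S\ell^{-2}$. The sum over $m$ is
  at most $C\theta^2S\ell_0^{-2}\le C\theta^2S^{-1/4}$.
\end{proof}

\subsection{The start of the interpolation}

\begin{lemma}
  \label{lem:start}
  There are an integer $k_0\ge1$ and a constant $c>0$ with the following
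  property. If $r$ is extremal, $T=k_0r^2$ and $X\ge4KT$, then
  $Y_s\ge c\,\theta^2$ for some $s\in(2T,4T]$.
\end{lemma}

\begin{proof}
  We construct many terms of the sums $Y_s$ by gluing four independent walks.

  \emph{The inner walks.} Let $c_k$ be the total weight of the walks from $0$
  with exactly $k$ sites, and let $k\le2T$. By \ref{W4},
  $\sum_{k'\le k}c_{k'}\le2KT\le X/2$. Cutting a longer walk after its $k$th
  site and using \ref{W3}, we get
  $X/2\le\sum_{k'>k}c_{k'}\le2d\,c_kX$. Thus $c_k\ge1/(4d)$, and the walks from
  $0$ with $T<|\omega|\le2T$ have total weight at least $T/(4d)$. By \ref{W3}
  and \eqref{eq:U}, the walks from $0$ that end in $\{|x|_\infty\le r\}$ have
  total weight at most $C_0r^2$. Fix $k_0\ge8dC_0$. Let $\mathcal F$ be the set
  of walks from $0$ with $T<|\omega|\le2T$ that end at height greater than $r$.
  By \ref{W1}, the total weight of $\mathcal F$ is at least $T/(16d^2)$.

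  Let $\gamma$ be a random element of $\mathcal F$ with law proportional to
  $z$, and let $y$ be its endpoint. Cut a walk just after a visit to $u$. The
  sum over the second piece, which may be empty, is at most $1+4dKT$ by
  \ref{W4}. The sum over the first piece is at most $KU(u)$. The same argument
  applies to the reversed walk. Dividing by the weight of $\mathcal F$ gives
  \begin{equation}
    \label{eq:innerlt}
    \EE N_\gamma(u)\le CU(u),\qquad \EE N_\gamma(y+u)\le CU(u).
  \end{equation}

  \emph{The outer walks.} Let $\alpha$ be a random walk from $0$ with law
  $z/h(r)$ on the walks counted by $h(r)$. Cut just before a visit to $u$, and
  sum over the first piece by \ref{W3}. For $u_1\ge-r$ we obtain, using
  \eqref{eq:extremal},
  \begin{equation}
    \label{eq:outerlt}
    \EE N_\alpha(u)\le CU(u)\frac{h(r+u_1)}{h(r)}
    \le CU(u)\Bigl(1+\frac{|u|}r\Bigr)\le C\bigl(U(u)+r^{-3}\bigr).
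  \end{equation}
  For $u_1<-r$ the left-hand side vanishes.

  \emph{Gluing.} Take independent copies $\gamma_1,\gamma_2$ of $\gamma$ and
  $\alpha_1,\alpha_2$ of $\alpha$. Translate $\gamma_2$ to start at $e_2$. Then
  translate $\alpha_i$ to start at $y_i+e_2$, where $y_i$ is the endpoint of
  $\gamma_i$. Let $\omega$ consist of the reversal of $\alpha_1$, the reversal
  of $\gamma_1$, then $\gamma_2$, then $\alpha_2$. Every site of $\alpha_1$ and
  $\alpha_2$ has positive height, while $\gamma_1$ starts at height $0$. So the
  lowest sites of $\omega$ lie in $\gamma_1$ or $\gamma_2$. Up to translation,
  we have constructed a term of $sY_s$ with outer pieces given by
  $\alpha_1,\alpha_2$, and with $s=|\gamma_1|+|\gamma_2|\in(2T,4T]$. This term
  and the value of $|\gamma_1|$ determine the four walks, so each term arises
  at most $T$ times. By \ref{W2} its weight \eqref{eq:W} is at least
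  \[
    z(\alpha_1)z(\alpha_2)z(\gamma_1)z(\gamma_2)\,3^{-\mathcal I},\qquad
    \mathcal I=I(\gamma_1,\gamma_2)+I(\gamma_1+\gamma_2,\alpha_1+\alpha_2).
  \]
  Jensen's inequality now gives
  \begin{equation}
    \label{eq:jensen}
    T\sum_{2T<s\le4T}sY_s\ge cT^2h(r)^2\,3^{-\EE\mathcal I}.
  \end{equation}

  By \eqref{eq:innerlt} and $U\in\ell^2(\ZZ^d)$ we have
  $\EE I(\gamma_1,\gamma_2)\le C$. By \eqref{eq:outerlt},
  \[
    \EE I(\gamma_j,\alpha_i)\le C\,\EE\sum_uN_{\gamma_j}(u)U(u-y_i)+CTr^{-3}.
  \]
  The last term is at most $Ck_0$. If $j=i$, the first term is bounded by the
  second estimate in \eqref{eq:innerlt}. If $j\ne i$, then $\gamma_j$ is
  independent of $y_i$, and we use the first estimate in \eqref{eq:innerlt} and
  the Cauchy--Schwarz inequality. Thus $\EE\mathcal I\le C$. The left-hand side
  of \eqref{eq:jensen} is at most $8T^3\max_{2T<s\le4T}Y_s$, and
  $h(r)^2/T=\theta^2/k_0$. The lemma follows.
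\end{proof}

\subsection{Proof of Proposition~\ref{prop:diffusive}}

Let $R$ be a large integer, to be chosen below. Since $h$ is bounded, $h(r)/r$
attains its maximum over the integers $r\ge R$. Let $r$ be a maximiser and let
$\theta=h(r)/r$. Since $h$ is non-decreasing, $r$ is extremal. Let $T=k_0r^2$.

If $X<4KT$, then $\theta^2\le X^2/r^2\le4Kk_0X$. Otherwise we combine
Lemma~\ref{lem:start}, Lemma~\ref{lem:interp}, and Lemma~\ref{lem:error} with
$S=2T,4T,8T,\dots$, to obtain
\[
  c\,\theta^2\le X+C\theta^2T^{-1/4}\le X+C\theta^2R^{-1/2}.
\]
The constants do not depend on $R$, so we may fix $R=R(d,K)$ such that
$CR^{-1/2}\le c/2$. In both cases $\theta^2\le CX$. Hence
$h(0)\le h(R)\le R\theta\le C\sqrt X$, and Lemma~\ref{lem:moment} completes the
proof. \qed

\section{Reflection positivity and existence of the amplitude}
\label{sec:RP}

In this section we prove Proposition~\ref{prop:limit}. Let $\mathcal V$ consist
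of the vectors $e_i$ and $e_i+e_j$ with $i\ne j$. We say that a function
$H\colon\RR^d\to[0,\infty]$ is \emph{concave on lines} if, for all
$v\in\mathcal V$ and all $q\in\RR^d$ orthogonal to $v$, the value $H(q+tv)$
depends on $t$ only through $1-\cos t$ and is a concave function of that
variable. For such $q$ and $v$, the function $\eps(q+tv)$ is \emph{affine} in
$1-\cos t$. For $v=e_i+e_j$ this is because $q_j=-q_i$ and
$\cos(t+q_i)+\cos(t-q_i)=2\cos q_i\cos t$.

\subsection{Concavity}

\begin{lemma}
  \label{lem:concave}
  If $\chi(\beta)<\infty$, then $1/\hat G_\beta$ is concave on lines.
\end{lemma}

\begin{proof}
  We first recall the spectral representation; compare \cite{Sokal,AD}. Fix
  $v\in\mathcal V$, and let $\Theta$ be the reflection in the hyperplane
  $v^\perp$. No edge of $\ZZ^d$ joins the two open half-spaces bounded by
  $v^\perp$. Consider \eqref{eq:gibbs} in a cube centred at $0$. Given the
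  spins on $v^\perp$, the spins on the two sides are independent, and their
  laws are mirror images. In the infinite volume limit this gives
  \[
    \sum_{x,y}\overline{f(x)}f(y)\,G_\beta(y-\Theta x)\ge0
  \]
  for all finitely supported $f$ on $\{x:x\cdot v\ge0\}$.

  For $q\perp v$ and $k\in\ZZ$, let
  $m_k=\sum_{x:\,x\cdot v=k}G_\beta(x)e^{iq\cdot x}$. This sequence is
  summable, and by symmetry it is real and even. Take
  $f(x)=c_{x\cdot v}\,e^{iq\cdot x}\indic{|x|\le L}$, where $(c_k)_{k\ge0}$ has
  finite support. Divide by the number of sites of $v^\perp$ with $|x|\le L$
  and let $L\to\infty$. The result is $\sum_{k,l\ge0}\bar c_kc_l\,m_{k+l}\ge0$.
  By Hamburger's theorem, $m_k=\int u^k\,\sigma(du)$ for $k\ge0$, for some
  positive measure $\sigma$. Since $m_{2k}\to0$, this measure is carried by
  $(-1,1)$. Since $\sum_km_{2k}<\infty$, we may sum under the integral to get
  \[
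    \hat G_\beta(q+tv)=\sum_{k\in\ZZ}m_ke^{ikt}=\int\frac{\sigma(du)}{a_u(t)},
    \qquad a_u(t)=\frac{1+u^2-2u\cos t}{1-u^2}>0.
  \]
  By the Cauchy--Schwarz inequality and its case of equality,
  \[
    \frac1{\hat G_\beta(q+tv)}
    =\inf\Bigl\{\int w(u)^2a_u(t)\,\sigma(du):\ w\ge0,\ \int w\,d\sigma=1\Bigr\}.
  \]
  Each $a_u(t)$ is affine in $1-\cos t$, so the infimum is concave.
\end{proof}

\subsection{A Harnack inequality}

\begin{lemma}
  \label{lem:harnack}
  Let $H\colon\RR^d\to[0,\infty]$ be concave on lines, and invariant under
  permutations and sign changes of the coordinates. Then
  $\lim_{p\to0}H(p)/\eps(p)$ exists in $[0,\infty]$.
\end{lemma}

\begin{proof}
  Let $\kappa=\liminf_{p\to0}H(p)/\eps(p)$. We may assume that
  $\kappa<\infty$. Fix $\kappa'<\kappa$, and let $\psi=H-\kappa'\eps$. There is
  a $\delta\in(0,1)$ such that $\psi(p)\ge0$ for $|p|\le\delta$. Since $\eps$
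  is affine on lines, $\psi(q+tv)$ is concave in $1-\cos t$.

  Suppose that $q+tv$ and $q+t'v$ have norm at most $\delta/4$, where
  $v\in\mathcal V$, $q\perp v$ and $t\ne0$. We claim that
  \begin{equation}
    \label{eq:move}
    \psi(q+t'v)\le2\max\{1,(t'/t)^2\}\,\psi(q+tv).
  \end{equation}
  Let $y=1-\cos t$, $y'=1-\cos t'$ and $y_0=1-\cos(\delta/2)$. As a function of
  $1-\cos t$, $\psi$ is non-negative and concave on $[0,y_0]$, and
  $y,y'\le y_0/2$. If $y'\ge y$, concavity on $[0,y']$ gives \eqref{eq:move}
  with the factor $y'/y\le(t'/t)^2$. If $y'<y$, concavity on $[y',y_0]$ gives
  it with the factor $(y_0-y')/(y_0-y)\le2$.

  Now let $0<|p|_\infty\le|p'|_\infty=s\le\delta/(8\sqrt d)$. By symmetry we
  may assume that $p$ and $p'$ have non-negative coordinates and that
  $p_1=|p|_\infty$. We pass from $p$ to $p'$ by the following moves. All the
  points involved have norm at most $\delta/4$, so \eqref{eq:move} applies to
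  each move.
  \begin{enumerate}[label=(\roman*)]
  \item Increase the first coordinate to $s$. This costs a factor
    $2s^2/|p|_\infty^2$.
  \item Decrease every other non-zero coordinate to $0$.
  \item For $j=2,\dots,d$ in turn, change coordinates $1$ and $j$ from $(s,0)$
    to $(2s,s)$, and then to $(s,s)$. The first of these moves has $v=e_1+e_j$,
    $t=s/2$ and $t'=3s/2$.
  \item We are now at $(s,\dots,s)$. Decrease each coordinate to the
    corresponding coordinate of $p'$.
  \end{enumerate}
  Each move in (ii)--(iv) costs a factor of at most $18$. Since $\eps(p)$ is
  comparable to $|p|_\infty^2$, we obtain
  \begin{equation}
    \frac{\psi(p')}{\eps(p')}\le C_d\,\frac{\psi(p)}{\eps(p)},
  \end{equation}
  where $C_d$ depends only on $d$. Let $p\to0$ along a sequence on which
  $H/\eps\to\kappa$. This gives
  $H(p')/\eps(p')\le\kappa'+C_d(\kappa-\kappa')$ for all sufficiently small
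  $p'\ne0$. Letting $\kappa'\uparrow\kappa$ shows that
  $\limsup_{p'\to0}H(p')/\eps(p')\le\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:limit}}

By \eqref{eq:leftcont}, $G$ is the increasing limit of a sequence $G^{(k)}$ of
summable Green's functions. By \ref{C3} we may assume that
$\hat G^{(k)}\le C/\eps$ and $G^{(k)}\le CU$. Since $U\in\ell^2(\ZZ^d)$, the
Fourier transforms converge in $L^2([-\pi,\pi]^d)$. Passing to a subsequence,
we may assume that $\hat G^{(k)}\to\hat G$ almost everywhere. Define
$H(p)=\liminf_k1/\hat G^{(k)}(p)$ for every $p$. Then $\hat G=1/H$ almost
everywhere, and $H\ge\eps/C$. A lower limit of concave functions is concave, so
Lemmas~\ref{lem:concave} and \ref{lem:harnack} show that
\begin{equation}
  \label{eq:fourier}
  \zeta=\lim_{p\to0}\frac{|p|^2}{H(p)}\quad\text{exists in }[0,\infty).
\end{equation}

Let $f\in C_c^\infty(\RR^d)$, and write
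$f(y)=(2\pi)^{-d}\int\tilde f(k)e^{ik\cdot y}\,dk$. Extending $\hat G$
periodically,
\[
  L^{-2}\sum_xG(x)f(x/L)=(2\pi)^{-d}\int_{\RR^d}\tilde f(k)\,L^{-2}\hat G(k/L)\,dk.
\]
On $\{|k|_\infty\le\pi L\}$ the integrand is bounded by
$C|\tilde f(k)|\,|k|^{-2}$. The rest of the integral tends to zero, because
$\tilde f$ decays rapidly and $\hat G$ is integrable over a period. By
\eqref{eq:fourier} and dominated convergence, the limit as $L\to\infty$ is
$A\int f(y)|y|^{2-d}\,dy$, where $A=\zeta\,\Gamma(d/2-1)/(4\pi^{d/2})$. Since
$G\ge0$, it follows that for every cube $Q\subset\RR^d$,
\begin{equation}
  \label{eq:cubes}
  L^{-2}\sum_{x\in LQ}G(x)\longrightarrow A\int_Q|y|^{2-d}\,dy.
\end{equation}

Finally we use \ref{C2} to make the convergence pointwise. By symmetry and
compactness, it suffices to consider a sequence of sites $x$ with
$x_1\ge\dots\ge x_d\ge0$, such that $L=|x|\to\infty$ and $x/L\to u$. Fix a
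small $\delta>0$. For large $L$ we have $G(x)\ge G(y)$ for all sites
$y\in L(u+[\delta,2\delta]^d)$. Averaging over $y$ and using \eqref{eq:cubes}
gives $\liminf L^{d-2}G(x)\ge A-O(\delta)$.

For the upper bound, raise each coordinate of $x$ that is smaller than
$3\delta L$ to $\lceil3\delta L\rceil$, and lower $x_1$ by the same total
amount. Call the resulting site $x'$. Since $x_1\ge L/\sqrt d$ and $\delta$ is
small, the diagonal inequality in \ref{C2} gives $G(x)\le G(x')$. Moreover
$x'/L\to u'$, where $|u'-u|\le C\delta$ and every coordinate of $u'$ is at
least $3\delta$. For large $L$, $G(x')\le G(y)$ for all sites
$y\in L(u'-[\delta,2\delta]^d)$. Hence
$\limsup L^{d-2}G(x)\le A+O(\delta)$. Let $\delta\downarrow0$. \qed

\section{Verification of hypotheses}
\label{sec:verification}

In this section we prove Proposition~\ref{prop:rep} and
Corollary~\ref{cor:gff}.

\subsection{The random walk representation in finite volume}

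Let $\rho=\frac12|\varphi|^2$, and write $\lambda(d\varphi)=f_0(\rho)\,d\varphi$.
For the sphere, $f_0$ is a point mass at $\rho=\frac12$. Define
$f_{k+1}(\rho)=\int_\rho^\infty f_k$ and
$\lambda_k(d\varphi)=f_k(\rho)\,d\varphi$. For a local time $M$ supported in
$\Lambda$, let $Z_\Lambda(M)$ and $\pair{\cdot}_M$ be the partition function
and expectation obtained from \eqref{eq:gibbs} by replacing $\lambda$ by
$\lambda_{M(x)}$ at each site $x$. Let
\[
  z_\Lambda(N)=\beta^{|N|}\frac{Z_\Lambda(N)}{Z_\Lambda(0)},\qquad
  G^\Lambda(a,b\mid M)=\tfrac1n\pair{\varphi_a\cdot\varphi_b}_M,
\]
and omit $M$ from the notation when $M=0$. Integration by parts gives
$\int\varphi^iF\,d\lambda_k=\int\partial_iF\,d\lambda_{k+1}$. Iterating this
identity yields the representation of \cite{BFS}; see also \cite{FFS}:
\begin{equation}
  \label{eq:BFS}
  \beta^k\pair{\varphi^{i_1}_{x_1}\cdots\varphi^{i_{2k}}_{x_{2k}}}_M
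  =\sum_\pi\ \sum_{\omega^{(1)},\dots,\omega^{(k)}}
  z_\Lambda(\omega^{(1)}+\dots+\omega^{(k)}\mid M).
\end{equation}
Here $\pi$ runs over the pairings of the $2k$ factors in which paired factors
have the same component index, and $\omega^{(l)}$ runs over the walks in
$\Lambda$ that join the sites of the $l$th pair. In particular,
\begin{equation}
  \label{eq:BFS2}
  \beta G^\Lambda(a,b\mid M)=\sum_{\omega\colon a\to b}z_\Lambda(\omega\mid M).
\end{equation}

\begin{lemma}
  \label{lem:finite}
  For every $\beta>0$ and all local times supported in $\Lambda$:
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item $G^\Lambda(a,b\mid M)\le G^\Lambda(a,b)$;
  \item $\beta^{-|N|}z_\Lambda(N\mid M)$ is non-increasing in $\beta$ and in
    $\Lambda$;
  \item $z_\Lambda$ satisfies the inequality \ref{W2}.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The sphere is the limit as $g\to\infty$ of the normalised measures
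  proportional to $e^{-g(\rho-1/2)^2}d\varphi$. For fixed $\Lambda$ the
  quantities in the lemma converge in this limit, so it is enough to treat
  \eqref{eq:lambda}. Then $f_0$ is log-concave, hence so is every $f_k$, and
  \[
    q_k(\rho)=\frac{f_{k+1}(\rho)}{f_k(\rho)}
    =\int_0^\infty\frac{f_k(\rho+t)}{f_k(\rho)}\,dt
  \]
  is bounded and non-increasing. With $q_x=q_{M(x)}(\frac12|\varphi_x|^2)$,
  \[
    z_\Lambda(\delta_x\mid M)=\beta\pair{q_x}_M,\qquad
    \pair{F}_{M+\delta_x}=\frac{\pair{Fq_x}_M}{\pair{q_x}_M}.
  \]
  By \ref{C1}, $\pair{\varphi_a\cdot\varphi_b;q_x}_M\le0$. This proves (a). It
  also shows that $\pair{q_x}_M$ is non-increasing in each coupling. Since
  $z_\Lambda(N\mid M)$ is a product of $|N|$ factors of the form
  $z_\Lambda(\delta_x\mid M'')$, (b) follows.

  By the same product formula, (c) follows from the two inequalities
  \begin{align}
    z_\Lambda(\delta_x\mid M+\delta_y)&\ge z_\Lambda(\delta_x\mid M)
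    \qquad(y\ne x),\label{eq:offdiag}\\
    z_\Lambda(\delta_x\mid M+\delta_x)&\ge\tfrac13z_\Lambda(\delta_x\mid M).
    \label{eq:diag}
  \end{align}
  The first states that $\pair{q_x;q_y}_M\ge0$, which holds by \ref{C1}. For
  the second, let $Z_k$ be the partition function with $M(x)=k$ and the other
  values of $M$ fixed. For $\xi\in\RR^n$,
  \[
    \int e^{\xi\cdot\varphi}\lambda_k(d\varphi)
    =\sum_{j\ge0}c_j|\xi|^{2j}\int_0^\infty\rho^{j+n/2-1}f_k(\rho)\,d\rho,
  \]
  with $c_j>0$ independent of $k$. For $s>0$, $k$ integrations by parts give
  \[
    \int_0^\infty\rho^{s-1}f_k(\rho)\,d\rho
    =\Gamma(s)\int_0^\infty\frac{\rho^k}{\Gamma(s+k)}\,\rho^{s-1}f_0(\rho)\,d\rho.
  \]
  Therefore $Z_k$ is the integral of $u_k=\rho^k/\Gamma(s+k)$ with respect to a
  positive measure on the pairs $(\rho,s)$ with $s\ge\frac12$, and this measure
  does not depend on $k$. Since
  $u_{k+1}^2=\frac{s+k+1}{s+k}u_ku_{k+2}\le3u_ku_{k+2}$, the Cauchy--Schwarz
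  inequality gives $Z_{k+1}^2\le3Z_kZ_{k+2}$. This is \eqref{eq:diag}.
\end{proof}

Let $\beta\in[\beta_c/2,\beta_c)$ and write $\chi=\chi(\beta)$. By
\eqref{eq:BFS2}, Lemma~\ref{lem:finite}(a) and \ref{C3}, the weight $z_\Lambda$
satisfies the bounds \ref{W3} with $X$ replaced by $\beta\chi$. Note that
$\chi\ge G^{\{0\}}(0,0)>0$. Cutting at a visit to $w$, we obtain
\begin{equation}
  \label{eq:mark}
  \begin{gathered}
  \sum_{\omega\colon a\to b}z_\Lambda(\omega)N_\omega(w)\le CU(w-a)U(b-w),\\
  \sum_{\omega\colon a\to\cdot}z_\Lambda(\omega)N_\omega(w)\le C\chi\,U(w-a),
  \qquad
  \sum_{\omega}z_\Lambda(\omega)N_\omega(w)\le C\chi^2,
  \end{gathered}
\end{equation}
where the last sum is over all walks in $\Lambda$. The first bound uses only
$\beta G^\Lambda(a,b)\le CU(b-a)$, so it holds for all $\beta<\beta_c$ and also
at the critical points.

\subsection{The susceptibility}

\begin{lemma}
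  \label{lem:chi}
  There is a constant $C=C(d,\lambda)$ such that
  $\chi(\beta)\le C/(\beta_c-\beta)$ for all $\beta<\beta_c$.
\end{lemma}

\begin{proof}
  Let $\beta\in[\beta_c/2,\beta_c)$ and let $\Lambda$ be a cube. Constants will
  not depend on $\beta$ or $\Lambda$. Let
  $\Sigma=\sum_{a,b\in\Lambda}G^\Lambda(a,b)$. By monotone convergence,
  $\Sigma/|\Lambda|\to\chi$ as $\Lambda\uparrow\ZZ^d$. Let $\partial_{uv}$ be
  the derivative with respect to the coupling on the edge $\{u,v\}$. Then
  $\partial_{uv}\Sigma\ge0$, and the derivative in $\beta$ is
  $\Sigma'=\sum_{\{u,v\}}\partial_{uv}\Sigma$. We apply \eqref{eq:BFS} to
  $\partial_{uv}G^\Lambda(a,b)=\pair{\varphi^1_a\varphi^1_b;\varphi_u\cdot\varphi_v}$
  and obtain $\beta^2\Sigma'=\mathsf A-n\beta\mathsf B$, where
  \begin{gather*}
    \mathsf A=\sum_{(u,v):\,u\sim v}\ \sum_{\omega\colon u\to\cdot}\
    \sum_{\omega'\colon v\to\cdot}z_\Lambda(\omega+\omega'),
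    \qquad
    \mathsf B=\sum_{\{u,v\}:\,u\sim v}\ \sum_{\eta\colon u\to v}z_\Lambda(\eta)\Delta(\eta),\\
    \Delta(\eta)=\sum_{a,b\in\Lambda}\bigl(G^\Lambda(a,b)-G^\Lambda(a,b\mid\eta)\bigr).
  \end{gather*}

  \emph{The term $\mathsf A$.} Consider the measure
  $z_\Lambda(\omega)z_\Lambda(\omega')$ on the terms of $\mathsf A$. Its total
  mass is $(2d+o(1))|\Lambda|\beta^2\chi^2$ as $\Lambda\uparrow\ZZ^d$. By
  \eqref{eq:mark} and $U\in\ell^2$, the integral of $I(\omega,\omega')$ is at
  most $C|\Lambda|\chi^2$. By \ref{W2} and Jensen's inequality,
  $\mathsf A\ge c_1|\Lambda|\chi^2$ once $\Lambda$ is large enough, depending
  on $\beta$.

  \emph{Long walks $\eta$.} By \ref{W2},
  $z_\Lambda(\omega)-z_\Lambda(\omega\mid\eta)\le z_\Lambda(\omega)I(\omega,\eta)$.
  With \eqref{eq:BFS2} and \eqref{eq:mark} this gives
  $\Delta(\eta)\le C|\eta|\chi^2$. Let $N_{\rm in}$ and $N_{\rm out}$ count the
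  visits of $\eta$ to the ball of radius $r$ about $u$ and to its complement.
  Then $|\eta|\indic{|\eta|>L}\le2N_{\rm out}+4N_{\rm in}^2/L$. Cutting at one
  visit for the first term and at two visits for the second, and using
  \eqref{eq:U},
  \[
    \sum_{\eta\colon u\to v,\ |\eta|>L}z_\Lambda(\eta)|\eta|\le C\bigl(r^{-1}+r^4/L\bigr).
  \]
  We can therefore fix $r$, and then $L$, so that the walks with $|\eta|>L$
  contribute at most $\frac12c_1|\Lambda|\chi^2$ to $n\beta\mathsf B$.

  \emph{Short walks $\eta$.} Let $|\eta|\le L$, and let $\mathcal E$ be the set
  of edges of $\Lambda$ that meet $\eta$. Let $G_{[s]}$ and $Z_{[s]}$ be the
  two-point function and partition function with $M=0$ and with the couplings
  on $\mathcal E$ lowered to $s\in[0,\beta]$. When these couplings vanish the
  sites of $\eta$ are isolated. So, by \ref{C1},
  $G^\Lambda(a,b\mid\eta)\ge G_{[0]}(a,b)$ unless $a=b$ is a site of $\eta$.
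  The positivity of the coefficients in \ref{C1} gives
  \[
    \partial_{xy}G_{[s]}(a,b)\le\bigl(Z_{[\beta]}/Z_{[s]}\bigr)^2\,\partial_{xy}G^\Lambda(a,b).
  \]
  Also
  $\log(Z_{[\beta]}/Z_{[s]})\le n\beta\sum_{\{x,y\}\in\mathcal E}G^\Lambda(x,y)\le CL$.
  Integrating over $s$ yields
  \[
    \Delta(\eta)\le C_L\Bigl(1+\sum_{\{x,y\}\in\mathcal E}\partial_{xy}\Sigma\Bigr).
  \]
  Since $\sum_{\eta\colon u\to v}z_\Lambda(\eta)\le C$, and $\mathcal E$ lies
  within distance $L$ of $u$, the short walks contribute at most
  $C_L(|\Lambda|+\Sigma')$ to $n\beta\mathsf B$.

  \emph{Conclusion.} For large $\Lambda$ we have shown that
  $(\beta^2+C_L)\Sigma'\ge|\Lambda|(\frac12c_1\chi^2-C_L)$. Since
  $\chi\uparrow\infty$, there are $\beta_0<\beta_c$ and $c>0$ such that
  $\liminf_\Lambda\Sigma'/|\Lambda|\ge c\chi^2$ for
  $\beta\in[\beta_0,\beta_c)$. Let $\beta_0\le\beta_1\le\beta<\beta_c$. By
  Fatou's lemma,
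  \[
    \chi(\beta)\ge F(\beta):=\chi(\beta_1)+c\int_{\beta_1}^\beta\chi(t)^2\,dt.
  \]
  Hence $(1/F)'\le-c$ almost everywhere on $[\beta_1,\beta_c)$, and so
  $c(\beta_c-\beta_1)\le1/\chi(\beta_1)$. For $\beta_1<\beta_0$ the lemma
  follows from the monotonicity of $\chi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rep}}

Let $\beta<\beta_c$. By Lemma~\ref{lem:finite}(b), the limit
$z(N)=z_\beta(N)=\lim_{\Lambda\uparrow\ZZ^d}z_\Lambda(N)$ exists and does not
depend on the exhaustion. This gives \ref{W1}. Cutting after the first site in
\eqref{eq:BFS2} shows that
$\beta G^{\{x\}}(x,x)\le\beta G^\Lambda(x,x)\le Cz_\Lambda(\delta_x)$. Thus
$z(\delta_x)>0$, and by Lemma~\ref{lem:finite}(c),
$z(N)\ge3^{-|N|^2}z(\delta_0)^{|N|}>0$. So $z$ is a weight, and \ref{W2} passes
to the limit.

Summing the first bound of \eqref{eq:mark} over $w$ shows that
$\sum_{\omega\colon a\to b}z_\Lambda(\omega)|\omega|$ is bounded uniformly in
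$\Lambda$. We may therefore pass to the limit in \eqref{eq:BFS2} with $M=0$.
For general $M$ we use Fatou's lemma and Lemma~\ref{lem:finite}(a). The result
is
\begin{equation}
  \label{eq:infvol}
  \sum_{\omega\colon a\to b}z(\omega\mid M)\le\beta G_\beta(b-a)
  =\sum_{\omega\colon a\to b}z(\omega).
\end{equation}
Hence $X=\beta\chi(\beta)<\infty$, and \ref{W3} follows from \ref{C3}.

For \ref{W4}, let $T\ge1$ and $\beta'=\beta e^{-1/T}$. If $|\omega|\le T$, then
Lemma~\ref{lem:finite}(b) gives
$z_\beta(\omega\mid M)\le e\,z_{\beta'}(\omega\mid M)$. By \eqref{eq:infvol} at
$\beta'$ we may take $V_T=e\beta'G_{\beta'}$. Since
$\beta_c-\beta'\ge\beta/(2T)$, Lemma~\ref{lem:chi} gives $\sum_xV_T(x)\le CT$.
The pointwise bounds on $V_T$ now follow from \ref{C2} and \ref{C3}. None of
the constants in \ref{W3} and \ref{W4} depends on $\beta$. \qed

\subsection{Proof of Corollary~\ref{cor:gff}}
\label{sec:gff}

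We follow Fr\"ohlich \cite{Fro82}. Fix a pairing in \eqref{eq:BFS}, with $M=0$
and critical parameters, and let $(a_l,b_l)$ be the sites of its $l$th pair. By
Lemma~\ref{lem:finite}(a), its contribution is at most
$\prod_l\beta G^\Lambda(a_l,b_l)$. By Lemma~\ref{lem:finite}(c) and the first
bound in \eqref{eq:mark}, it falls short of this product by at most
\[
  C_k\sum_{l<l'}\Bigl(\sum_wU(a_l-w)U(b_l-w)U(a_{l'}-w)U(b_{l'}-w)\Bigr)
  \prod_{j\ne l,l'}U(b_j-a_j).
\]
These bounds are uniform in $\Lambda$. In particular all moments are uniformly
bounded, so the bounds pass to the infinite volume limit.

Now sum against the test function. Each factor $U(b_j-a_j)$ contributes $O(1)$.
The bracket contributes at most
\[
  CL^{-2d-4}\sum_w\Bigl(\sum_{|x|\le CL}U(x-w)\Bigr)^4\le CL^{4-d},
\]
which tends to zero. Thus the even moments of
$L^{-(d+2)/2}\sum_xf(x/L)\cdot\varphi_x$ satisfy Wick's rule in the limit
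$L\to\infty$, and the odd moments vanish by symmetry. By
Theorem~\ref{thm:main}, the bound $G\le CU$ and dominated convergence, the
variance converges to the stated integral. The corollary follows by the method
of moments. \qed

\begin{thebibliography}{99}

\bibitem{Aiz82} M.~Aizenman.
Geometric analysis of $\varphi^4$ fields and Ising models. I, II.
\emph{Comm. Math. Phys.} 86:1--48, 1982.

\bibitem{AD} M.~Aizenman and H.~Duminil-Copin.
Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models.
\emph{Ann. of Math.} 194:163--235, 2021.

\bibitem{AG} M.~Aizenman and R.~Graham.
On the renormalized coupling constant and the susceptibility in $\phi_4^4$ field theory and the Ising model in four dimensions.
\emph{Nuclear Phys. B} 225:261--288, 1983.

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich and T.~Spencer.
The random walk representation of classical spin systems and correlation inequalities.
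\emph{Comm. Math. Phys.} 83:123--150, 1982.

\bibitem{BHH} D.~C.~Brydges, T.~Helmuth and M.~Holmes.
The continuous-time lace expansion.
\emph{Comm. Pure Appl. Math.} 74:2251--2309, 2021.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade.
A random walk approach to high-dimensional critical phenomena.
arXiv:2605.21438, 2026.

\bibitem{DP} H.~Duminil-Copin and R.~Panis.
New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions.
\emph{Comm. Math. Phys.} 406, 2025. arXiv:2404.05700.

\bibitem{FFS} R.~Fern\'andez, J.~Fr\"ohlich and A.~D.~Sokal.
\emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}.
Springer, 1992.

\bibitem{Fro82} J.~Fr\"ohlich.
On the triviality of $\lambda\varphi_d^4$ theories and the approach to the critical point in $d\ge4$ dimensions.
\emph{Nuclear Phys. B} 200:281--296, 1982.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer.
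Infrared bounds, phase transitions and continuous symmetry breaking.
\emph{Comm. Math. Phys.} 50:79--95, 1976.

\bibitem{Ginibre} J.~Ginibre.
General formulation of Griffiths' inequalities.
\emph{Comm. Math. Phys.} 16:310--328, 1970.

\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh.
Further results on the rate of convergence to the connective constant of the hypercubical lattice.
\emph{Quart. J. Math. Oxford} 13:108--110, 1962.

\bibitem{Hegerfeldt} G.~C.~Hegerfeldt.
Correlation inequalities for Ising ferromagnets with symmetries.
\emph{Comm. Math. Phys.} 57:259--266, 1977.

\bibitem{Lieb} E.~H.~Lieb.
A refinement of Simon's correlation inequality.
\emph{Comm. Math. Phys.} 77:127--135, 1980.

\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e.
Correlation functions and boundary conditions in the Ising ferromagnet.
\emph{J. Stat. Phys.} 17:245--262, 1977.

\bibitem{Panis} R.~Panis.
Mass scaling of the near-critical Ising model in dimensions $d\ge4$.
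arXiv:2608.24868, 2026.

\bibitem{Park} J.~Park.
Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$.
arXiv:2511.06321, 2025.

\bibitem{Qiu} Z.~Qiu.
Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$.
arXiv:2611.35889, 2026.

\bibitem{Rivasseau} V.~Rivasseau.
Lieb's correlation inequality for plane rotors.
\emph{Comm. Math. Phys.} 77:145--147, 1980.

\bibitem{Sakai07} A.~Sakai.
Lace expansion for the Ising model.
\emph{Comm. Math. Phys.} 272:283--344, 2007.

\bibitem{Sakai15} A.~Sakai.
Application of the lace expansion to the $\varphi^4$ model.
\emph{Comm. Math. Phys.} 336:619--648, 2015.

\bibitem{Sakai22} A.~Sakai.
Correct bounds on the Ising lace-expansion coefficients.
\emph{Comm. Math. Phys.} 392:783--823, 2022.

\bibitem{Schrader} R.~Schrader.
New correlation inequalities for the Ising model and $P(\phi)$ theories.
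\emph{Phys. Rev. B} 15:2798--2803, 1977.

\bibitem{Simon} B.~Simon.
Correlation inequalities and the decay of correlations in ferromagnets.
\emph{Comm. Math. Phys.} 77:111--126, 1980.

\bibitem{ST} G.~Slade and A.~Tomberg.
Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model.
\emph{Comm. Math. Phys.} 342:675--737, 2016.

\bibitem{Sokal} A.~D.~Sokal.
An alternate constructive approach to the $\varphi_3^4$ quantum field theory, and a possible destructive approach to $\varphi_4^4$.
\emph{Ann. Inst. H. Poincar\'e Sect. A} 37:317--398, 1982.

\end{thebibliography}

\end{document}
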